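# Looking inside a circuit helps: a counterexample to the scaled-down Rice conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barak, Goldreich, Impagliazzo, Rudich, Sahai, Vadhan and Yang proposed a complexity-theoretic analogue of Rice's theorem, now called the Black-Box Hypothesis. It says that a property of Boolean functions that can be decided efficiently from a circuit can also be decided efficiently from an oracle and a bound on the circuit size. We show that it is false under two standard assumptions: one-way functions exist, and $\mathsf E$ requires exponential-size circuits. The counterexample is a total property in $\mathsf P$. One-way functions alone refute the nonuniform hypothesis. If exponentially hard one-way functions exist, we also refute the conjecture of Impagliazzo, Kabanets, Kolokolova, McKenzie and Romani that the hypothesis fails only if Circuit-SAT is easy.

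## 1. Introduction

### The problem

Circuits have binary NAND gates. The size $|C|$ counts inputs and gates, and $[C]$ is the function computed by $C$. A set $L$ of single-output circuits is *semantic* if membership of $C$ depends only on $[C]$.

A *black-box algorithm for $L$ with time $T$* is a randomized oracle algorithm $S$ with the following property. For every circuit $C$ with $n$ inputs and size $s$, the computation $S^{[C]}(1^n,1^s)$ takes at most $T(s)$ steps and decides whether $C\in L$ with probability at least $2/3$. Since dummy gates can be added, $S$ is also correct when $s$ is only an upper bound on the size. A *nonuniform* black-box algorithm is a family of randomized oracle circuits of size $T(s)$ with the same guarantee.

> **Black-Box Hypothesis (BBH)** [1]. Every semantic language in $\mathsf{BPP}$ has a polynomial-time black-box algorithm.

### Previous results

Barak et al. [1] stated BBH in 2001. They observed that it fails if $\mathsf{NP}\subseteq\mathsf{BPP}$. They also proved that its generalization to *promise problems* fails if one-way functions exist, and left the conjecture itself open.

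Impagliazzo, Kabanets, Kolokolova, McKenzie and Romani [9] showed that certain kinds of counterexample would give satisfiability algorithms. A counterexample with high sensitivity at a function of subexponential circuit complexity gives subexponential-size circuits for Circuit-SAT. They conjectured that BBH is false if and only if Circuit-SAT is easy.

Bitansky and Paneth [2] strengthened the unobfuscatable functions of [1], so that a secret can be extracted from any circuit that approximates the function. They use trapdoor permutations, or one-way functions when the circuit may abstain but never errs. Their guarantee still depends on a promise about the circuit.

I know of no previous refutation of BBH for total properties from any hardness assumption.

### New results

We use the standard derandomization assumption of Impagliazzo and Wigderson [10].

> **(IW)** For some $\gamma>0$, some language in $\mathsf E=\mathsf{DTIME}(2^{O(n)})$ requires circuits of size $2^{\gamma n}$ for all large $n$.

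**Theorem 1.** *Assume (IW). There is a semantic language $L\in\mathsf P$ with the following properties.*

- *(a) If one-way functions exist, then $L$ has no polynomial-time black-box algorithm. Hence BBH is false.*
- *(b) If subexponentially secure pseudorandom functions exist, then every black-box algorithm for $L$ takes time $2^{s^{\Omega(1)}}$.*
- *(c) If $L$ has a polynomial-time black-box algorithm, then for some $\varepsilon>0$ there is a natural property against circuits of size $2^{\varepsilon\ell}$.*

A natural property [12] here means a set of truth tables, decidable in time polynomial in their length, that for all large $\ell$ contains at least half of the $\ell$-variable functions and none that has a circuit of the stated size.

**Theorem 2.** *If there are one-way functions secure against polynomial-size circuits, then some semantic language in $\mathsf{P/poly}$ has no polynomial-size nonuniform black-box algorithm.*

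Call a polynomial-time, length-preserving function *exponentially hard* if, for some $\gamma>0$ and all large $r$, circuits of size $2^{\gamma r}$ invert it on a random $r$-bit input with probability at most $2^{-\gamma r}$.

**Corollary 3.** *If an exponentially hard one-way function exists, then BBH is false, although satisfiability of $r$-input circuits of size $\mathrm{poly}(r)$ requires circuits of size $2^{\Omega(r)}$. Thus the conjecture of [9] fails under this assumption.*

### Method

We share the themes of black boxes, white boxes and self-reference with Kavvos's account of intensionality [11]. There, an *exposure* $Q$ transforms programs compositionally, but may send equivalent programs to inequivalent ones. An *evaluator* $\epsilon$ satisfies $\epsilon\circ Q(C)=C\circ\epsilon$. So $Q(C)$ may depend on the code of $C$, while its decoded result depends only on $[C]$. A counterexample to BBH needs exactly this combination.

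Our construction resembles a probabilistic version, in which $Q$ evaluates a circuit gate by gate on encoded bits and $\epsilon$ decodes. A function $f$ supplies the tables that implement $Q$, and we apply $Q$ to the code of $f$ itself. This self-application releases a secret key. The device of a hidden point, encrypted gates and a release test comes from [1]. No category theory is needed below.

The obstacle is totality. We must classify every function, including those with corrupted tables. Checking that a table is exactly right is a $\mathsf{coNP}$-hard task. Estimating its error rate and applying a threshold can give different answers on equivalent circuits. We overcome this in three steps.

1. We define a notion of "few errors" that is semantic and exactly decidable from any circuit (Section 3).
2. We let $L$ say that *there exists* a key relative to which the tables have few errors (Section 4).
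3. We make self-application tolerate these errors on circuits of any size, so that the key can always be found and then checked (Section 5).

Section 6 proves the black-box lower bound.

## 2. Standard tools

Besides Hoeffding's inequality, we use two published results.

**Fact A** [10]. Under (IW), one can compute in time $\mathrm{poly}(t)$ a nonempty multiset of $t$-bit strings on which every circuit of size at most $t$ has acceptance frequency within $1/t$ of its acceptance probability. A circuit with fewer than $t$ inputs reads a prefix.

**Fact B** [5, 7]. If one-way functions exist, there is a polynomial-time computable keyed family of functions $\{0,1\}^\ell\to\{0,1\}$, with keys of length $\mathrm{poly}(\ell)$, that no probabilistic polynomial-time oracle algorithm distinguishes from a random function with non-negligible advantage. The same implication holds for security against polynomial-size circuits.

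Such a family is *subexponentially secure* if, for some $0<\gamma<1$ and all large $\ell$, oracle circuits of size $2^{\ell^\gamma}$ have advantage less than $1/4$.

Let $\Omega=(\Omega_j)_{j\ge1}$, where $\Omega_j$ is a nonempty multiset of $\mathrm{poly}(j)$ strings of length $j$. For $g:\{0,1\}^r\to\{0,1\}$ and $j\ge r$, put

$$\mu(g)=\mathbb E_{x\in\{0,1\}^r}\,g(x),\qquad \mu_j(g)=\mathbb E_{\omega\in\Omega_j}\,g(\omega_1,\dots,\omega_r).$$

Call $\Omega$ a *sampling sequence* if

$$|\mu_j(g)-\mu(g)|\le j^{-3}\quad\text{whenever $g$ has a circuit of size at most $j$.}\tag{1}$$

Sampling sequences exist unconditionally. There are $2^{O(j^2)}$ circuits of size at most $j$, so $O(j^8)$ random strings suffice by Hoeffding's inequality and a union bound. Under (IW), some sampling sequence is computable in time $\mathrm{poly}(j)$: apply Fact A with $t=j^3$ and truncate the strings.

Fix a sampling sequence. We call an algorithm *$\Omega$-polynomial* if it runs in polynomial time when also given $\Omega_1,\dots,\Omega_J$, for a suitable $J$ polynomial in its input length.

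## 3. A semantic test for few errors

For an integer $k\ge1$, call $g:\{0,1\}^r\to\{0,1\}$ **$k$-thin** if

$$\mu_j(g)\le\theta_j:=\frac1k\Bigl(1-\frac1j\Bigr)\qquad\text{for every } j\ge j_0:=\max(r,4k).\tag{2}$$

This definition refers only to the function $g$. It imposes infinitely many tests, but the thresholds rise faster than the estimates for a small circuit can fluctuate.

**Lemma 4.**

1. *The zero function is $k$-thin.*
2. *If $g$ is $k$-thin, then $\mu(g)\le1/k$.*
3. *Given $1^k$ and any circuit for $g$, a deterministic $\Omega$-polynomial algorithm decides whether $g$ is $k$-thin.*

*Proof.* The first claim is immediate. The second follows because $\mu_j(g)\to\mu(g)$ by (1).

For the third, let the circuit have size $s$, and put $J=\max(s,j_0)$. Check (2) for $j_0\le j\le J$. If a check fails, $g$ is not $k$-thin. Suppose they all pass. Since $J\ge4k$,

$$\theta_{J+1}-\theta_J=\frac1{kJ(J+1)}\ge\frac1{2kJ^2}\ge\frac2{J^3}.$$

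For every $j>J$, two applications of (1) now give

$$\mu_j(g)\le\mu_J(g)+2J^{-3}\le\theta_J+2J^{-3}\le\theta_{J+1}\le\theta_j.$$

So $g$ is $k$-thin. ∎

Using the size of a program to cut off an infinite semantic test has a precedent in computability theory, in the work of Friedberg [4] and of Hoyrup and Rojas [8].

## 4. The property

Let $f:\{0,1\}^n\to\{0,1\}$ be arbitrary. Call an integer $m$ *admissible* if $m\ge16$ and $2m^2\le n$. For admissible $m$, put

$$Y=\{0,1\}^m,\qquad W=\{0,1\}^{4m},\qquad Z=\{0,1\}^{5m},\qquad X=Y\times\{0,1\}.$$

An element $(y,b)\in X$ is an *encoding*, and $y$ is its *label*. A *request* is either an index $i\in\{1,\dots,m\}$ or a tuple in $X^6$. Let $\mathrm{Req}$ be the set of requests, each written with $6m+7$ bits.

### Tables

From $f$ and $m$ we read five tables:

$$\begin{aligned}
H&:\mathrm{Req}\times W\to Y, & R&:Y\times Z\to Y, & G&:\mathrm{Req}\times W\times Z\to\{0,1\},\\
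P&:Y\to Y, & K&:X^m\to\{0,1\}^n.
\end{aligned}$$

Each bit of each entry is the value of $f$ at an *address*. The address consists of a three-bit table name that does not depend on $m$, the argument, the position of the bit, and padding zeros. Arguments have at most $m^2+m$ bits, and $3+m^2+m+\lceil\log_2n\rceil\le n$, so the addresses fit.

For $z\in Z$ and $w\in W$, define $z*w\in Y$ by

$$(z*w)_i=\bigoplus_{j=1}^{4m}z_{i+j}w_j.$$

For a request $q$, define

$$\begin{aligned}
\mathrm{lab}(q,w,z)&=(z*w)\oplus R\bigl(H(q,w),z\bigr),\\
\mathrm{Step}(q,w,z)&=\bigl(\mathrm{lab}(q,w,z),\,G(q,w,z)\bigr)\in X.
\end{aligned}$$

Both can be computed from $f$ without knowing any key.

### Keys

A *key* is a string $\kappa\in\{0,1\}^n$ that codes a tuple $(m,D,\alpha,\beta)$. Here $m$ is admissible, $D$ is a circuit with $m$ inputs and one output, and $\alpha,\beta\in Y$ with $\beta\ne0$. We fix an efficiently parsable code, with padding, in which a circuit of size $\sigma$ takes $O(\sigma\log\sigma)$ bits.

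A key gives each encoding a *value*,

$$\mathrm{val}(y,b)=b\oplus D(y).$$

It also gives each request a *target*. Put $\tau(i)=\alpha_i$, and

$$\tau(e_1,\dots,e_6)=\mathrm{NAND}\bigl(\mathrm{Maj}(v_1,v_2,v_3),\mathrm{Maj}(v_4,v_5,v_6)\bigr),\qquad v_j=\mathrm{val}(e_j).$$

The pair $(f,\kappa)$ determines $m+2$ Boolean *error functions*:

$$\begin{aligned}
g_i(w,z)&=\mathbf 1\bigl[\mathrm{val}(\mathrm{Step}(i,w,z))\ne\alpha_i\bigr] &&(1\le i\le m),\\
g_{\rm gate}(q,w,z)&=\mathbf 1\bigl[\mathrm{val}(\mathrm{Step}(q,w,z))\ne\tau(q)\bigr] &&(q\in X^6),\\
g_{\rm key}(y_1,\dots,y_m)&=\mathbf 1\bigl[K\bigl((y_i,D(y_i)\oplus\beta_i)_{i=1}^m\bigr)\ne\kappa\bigr].
\end{aligned}$$

The domain of each is a full Boolean cube.

**Definition.** Put $k=2^{15}m$. The function $f$ *matches* $\kappa$ if $P(\alpha)=\beta$ and all $m+2$ error functions are $k$-thin. Let

$$L=\{C:\ [C]\text{ matches some key}\}.$$

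The language $L$ is semantic by construction, and it involves no promise. It depends on $\Omega$, but not on any choice of cryptographic primitive.

**Lemma 5.** *Given $C$ and a string $\kappa$, a deterministic $\Omega$-polynomial algorithm decides whether $\kappa$ is a key that $[C]$ matches.*

*Proof.* Parse $\kappa$ and evaluate $P(\alpha)$. From $C$ and $\kappa$, construct circuits for the error functions in polynomial time. Apply Lemma 4 to each. ∎

## 5. Deciding the property from a circuit

We first show that even corrupted tables cannot bias the labels. The definition of $\mathrm{lab}$ is modelled on coin flipping with a hash-based commitment [3, 6]. The proof is that of the leftover hash lemma [7].

**Lemma 6.** *For arbitrary tables $H,R$ and any fixed request $q$, the distribution of $\mathrm{lab}(q,w,z)$ for uniform $w,z$ is within statistical distance $2^{-m}$ of uniform.*

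*Proof.* If $w\ne0$, the linear map $z\mapsto z*w$ is onto. Indeed, if $j$ is the last nonzero position of $w$, then $(z*w)_i$ is $z_{i+j}$ plus a combination of earlier bits of $z$. Hence $\Pr_z[z*w=z*w']=2^{-m}$ whenever $w\ne w'$.

Let $W_a=\{w:H(q,w)=a\}$, and suppose it is nonempty. Let $p_{a,z}$ be the distribution of $z*w$ for uniform $w\in W_a$, and let $u$ be the uniform distribution on $Y$. Counting collisions gives

$$\mathbb E_z\|p_{a,z}-u\|_2^2=\mathbb E_z\|p_{a,z}\|_2^2-2^{-m}\le1/|W_a|.$$

By Cauchy–Schwarz, $\mathbb E_z\|p_{a,z}-u\|_1\le(2^m/|W_a|)^{1/2}$. For fixed $a$ and $z$, adding $R(a,z)$ does not change the distance from $u$. So the distance of the label from uniform is at most

$$\sum_a\frac{|W_a|}{2^{4m}}\Bigl(\frac{2^m}{|W_a|}\Bigr)^{1/2}
=2^{-7m/2}\sum_a|W_a|^{1/2}
\le2^{-7m/2}\,(2^m2^{4m})^{1/2}=2^{-m}.\qquad∎$$

The next lemma is the self-application step. It controls errors by repeated majority votes, following von Neumann [13]. The error rate it tolerates does not depend on $|C|$. This is essential, because $L$ must be decided on arbitrarily large circuits for the same function.

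**Lemma 7 (Extraction).** *There is a randomized polynomial-time algorithm $\mathrm{Ext}(C,m)$ with the following property. If $[C]$ matches a key $\kappa$ with parameter $m$, then $\mathrm{Ext}(C,m)$ outputs $\kappa$ with probability at least $4/5$.*

*Proof.* From $m$ copies of $C$, build a NAND circuit $C_P$ with $m$ inputs and $m$ outputs that computes the table $P$. The constants needed for addresses can be generated from an input wire. Let $N$ be the size of $C_P$. Put $\delta=1/(50m)$, and let $M$ be the least power of two with $M\ge2\delta^{-2}\ln(10N)$.

A *bundle* is a list of $M$ requests. To *draw* from a bundle, choose an entry $q$ uniformly, choose fresh uniform $w,z$, and return $\mathrm{Step}(q,w,z)$. By Lemma 6, the label of a draw from any bundle is within $2^{-m}$ of uniform.

**The algorithm.** Assign a bundle to each wire of $C_P$, in topological order.

1. Input wire $i$ receives $M$ copies of the request $i$.
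2. The output wire of a gate receives $M$ independently generated requests. Each consists of three draws from the bundle of the gate's first input, followed by three draws from the bundle of its second input. All draws are independent.
3. Finally, draw $e_i$ from the bundle of the $i$-th output wire, independently for $1\le i\le m$. Output $K(e_1,\dots,e_m)$.

This takes polynomial time on every input.

**Analysis.** Suppose $[C]$ matches $\kappa=(m,D,\alpha,\beta)$. By Lemma 4, each error function has mean at most $1/k$. Say that a bundle *represents* a bit $v$ if a draw from it has value $v$ with probability at least $1-\delta$. We claim that, with probability at least $9/10$, every bundle represents the bit carried by its wire in the computation $C_P(\alpha)$.

This holds at the input wires, since $\mu(g_i)\le1/k\le\delta$.

Consider a gate. Condition on all earlier bundles, and suppose that its input bundles represent $v$ and $v'$. Let $q$ be one request generated for this gate. Each of its two majorities is wrong with probability at most $3\delta^2$, so

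$$\Pr_q[\tau(q)\ne\mathrm{NAND}(v,v')]\le6\delta^2.\tag{3}$$

Put $\eta(q)=\mathbb E_{w,z}\,g_{\rm gate}(q,w,z)$. For $\mathbf y\in Y^6$, let $\eta^*(\mathbf y)\in[0,1]$ be the maximum of $\eta$ over the 64 requests with labels $\mathbf y$. Bounding the maximum by the sum shows that $\eta^*$ has mean at most $64/k$ for uniform $\mathbf y$. The six labels of $q$ are independent, and each is within $2^{-m}$ of uniform. Therefore

$$\mathbb E_q\,\eta(q)\le64/k+6\cdot2^{-m}.\tag{4}$$

Let

$$\rho(q)=\Pr_{w,z}\bigl[\mathrm{val}(\mathrm{Step}(q,w,z))\ne\mathrm{NAND}(v,v')\bigr].$$

By (3) and (4), and because $m\ge16$,

$$\mathbb E_q\,\rho(q)\le6\delta^2+64/k+6\cdot2^{-m}\le\frac\delta8+\frac\delta8+\frac\delta4=\frac\delta2.$$

The probability that a draw from the new bundle has the wrong value is the average of $\rho$ over its $M$ independent entries. By Hoeffding's inequality, this average exceeds $\delta$ with probability at most $\exp(-M\delta^2/2)\le1/(10N)$. A union bound over the gates proves the claim.

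Now condition on bundles for which the claim holds. Since $C_P(\alpha)=P(\alpha)=\beta$, we have $\mathrm{val}(e_i)=\beta_i$ for all $i$, except with probability $m\delta$. The labels $y_i$ of the $e_i$ are jointly within $m2^{-m}$ of uniform. So $g_{\rm key}(y_1,\dots,y_m)=0$, except with probability $1/k+m2^{-m}$.

When both events hold, $e_i=(y_i,D(y_i)\oplus\beta_i)$ for all $i$, and the output is $\kappa$. The total failure probability is at most

$$\frac1{10}+\frac1{50}+\frac1k+m2^{-m}<\frac15.\qquad∎$$

**Proposition 8.** *A deterministic $\Omega$-polynomial algorithm decides $L$. Hence $L\in\mathsf{P/poly}$, and $L\in\mathsf P$ if $\Omega$ is computable in polynomial time.*

*Proof.* For each admissible $m$, run $\mathrm{Ext}(C,m)$ and test its output with Lemma 5. Accept if some test succeeds. This procedure never accepts a circuit outside $L$. By Lemma 7, it accepts every circuit in $L$ with probability at least $4/5$.

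For fixed $C$, its output is a function of its random bits. That function has a circuit of size at most $j$, for some $j\ge2$ given by a fixed polynomial in $|C|$. Run the procedure with each string of $\Omega_j$ as its random bits, and accept if some run accepts. By (1), this decides $L$. ∎

## 6. The black-box lower bound

Given $D,H,R$ and $\alpha$, the *honest gate table* is

$$G(q,w,z)=D(\mathrm{lab}(q,w,z))\oplus\tau(q).\tag{5}$$

This formula makes sense for any function $D:Y\to\{0,1\}$. With this table, $\mathrm{Step}(q,w,z)$ always has value $\tau(q)$.

**Lemma 9 (Hiding).** *Choose $D,H,R,\alpha$ independently and uniformly, and define $G$ by (5). Suppose an algorithm makes at most $t$ queries to $H,R,G$ and outputs at most $t$ elements of $Y$. Then its output contains $\alpha$ with probability at most $10t^2/2^m$.*

*Proof.* Modify the algorithm so that, before querying $G(q,w,z)$, it obtains $a=H(q,w)$ and $R(a,z)$. It remembers answers and never repeats a query. It now makes at most $t$ queries to each of $H$ and $R$.

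Call $(q,w,z)$ *complete* once both $H(q,w)$ and $R(H(q,w),z)$ have been queried. Its output label is $\mathrm{lab}(q,w,z)$. Its input labels are the labels that occur in $q$, of which there are at most six. Every query to $G$ is at a complete triple. Define two bad events.

- **(B1)** A query to $H$ returns a string that occurred earlier as an answer of $H$ or as the first argument of a query to $R$.
- **(B2)** A triple becomes complete, and its output label equals one of its own input labels, or an input or output label of a previously completed triple.

Sample the tables lazily, and consider the run up to the first bad event. Each query to $H$ causes (B1) with probability at most $2t/2^m$. As long as (B1) has not occurred, a query to $H$ completes no triple, and a query to $R$ completes at most one. The output label of that triple is uniform given the past, because the answer of $R$ is fresh. It therefore causes (B2) with probability at most $7t/2^m$. So a bad event occurs with probability at most $9t^2/2^m$.

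When a triple $(q,w,z)$ becomes complete without a bad event, sample $D$ at those of its input labels where it is still undefined. This determines $\tau(q)$. Then sample $D$ at its output label. Since (B2) has not occurred, this value has not been sampled before. By (5), $G(q,w,z)$ is a uniform bit, independent of $\alpha$ and of everything sampled earlier.

Up to the first bad event, the run can therefore be coupled with a run in which $H,R,G$ are independent random tables, all independent of $\alpha$. In that run the output contains $\alpha$ with probability at most $t/2^m$. Adding the two bounds proves the lemma. ∎

A black-box algorithm for $L$ now gives a test that separates all functions with small circuits from random functions.

**Proposition 10.** *There is an absolute integer constant $c$ with the following property. Let $S$ be a black-box algorithm for $L$ with time $T$. Let*

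$$\ell\ge192,\qquad m=\lfloor\ell/12\rfloor,\qquad\sigma\ge\ell,\qquad s\ge\sigma^c,\qquad t\ge T(s).$$

*There is a randomized algorithm $\mathcal A$ that takes these parameters and an oracle $h:\{0,1\}^\ell\to\{0,1\}$, runs in time $\mathrm{poly}(s,t)$, and satisfies:*

1. *If $h$ has a circuit of size at most $\sigma$, then $\mathcal A^h$ accepts with probability at least $1/3-2t/2^m$.*
2. *If $h$ is uniformly random, then $\mathcal A^h$ accepts with probability at most $10t^2/2^m$.*

*If $S$ is nonuniform, the same holds with $\mathcal A$ nonuniform.*

*Proof.* Read tables $D,H,R$ from disjoint addresses of $h$. The longest address has $2+(10m+7)+\lceil\log_2m\rceil\le\ell$ bits, so they fit.

If $h$ has a circuit of size $\sigma$, then $D$ has one of size $O(\sigma)$. Put $n=c_0\sigma^2$, where the absolute constant $c_0$ is large enough that $m$ is admissible and a key containing such a circuit fits in $n$ bits.

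For $\alpha\in Y$, define $f^0:\{0,1\}^n\to\{0,1\}$ as follows. Its tables $H$ and $R$, for parameter $m$, are those read from $h$. Its table $G$ is given by (5). It is zero at every other input.

The algorithm $\mathcal A$ chooses $\alpha$ uniformly and simulates $S^{f^0}(1^n,1^s)$ for at most $t$ steps. It accepts if $S$ queries an address of the entry $P(\alpha)$.

Suppose first that $h$ is random. Then $D,H,R$ are independent and uniform. Each query to $f^0$ can be answered with at most one query to $H$, $R$ or $G$. Apply Lemma 9 to the algorithm that simulates $S$ and outputs the arguments at which it queries $P$. This proves the second claim.

Now suppose that $h$ has a circuit of size at most $\sigma$, and fix the resulting circuit for $D$. For $\beta\ne0$, let $\kappa$ code $(m,D,\alpha,\beta)$. Obtain $f^\beta$ from $f^0$ by setting

$$P(\alpha)=\beta,\qquad K(e_1,\dots,e_m)=\kappa\ \text{ whenever }(\mathrm{val}(e_1),\dots,\mathrm{val}(e_m))=\beta.$$

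Both $f^0$ and $f^\beta$ are computed by $O(m)$ copies of the circuit for $h$ and $\mathrm{poly}(n)$ further gates. So both have circuits of size at most $\sigma^c$, for an absolute constant $c$.

The function $f^\beta$ matches $\kappa$, because $P(\alpha)=\beta$ and all the error functions are zero. The function $f^0$ matches no key, for any value of the parameter $m$. This is because it vanishes on every input that begins with the name of $P$, whereas matching requires a nonzero entry of $P$.

Thus $S$ accepts $f^\beta$ with probability at least $2/3$, and accepts $f^0$ with probability at most $1/3$. With the same random bits, the two runs agree until they query a point where the functions differ. Hence, for every $\alpha$ and every $\beta\ne0$, with probability at least $1/3$ the run on $f^0$ queries an address of one of these entries:

- $P(\alpha)$;
- $K(e_1,\dots,e_m)$, for some tuple whose vector of values is $\beta$.

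The run on $f^0$ does not depend on $\beta$. Averaged over uniform nonzero $\beta$, the second event therefore has probability at most $t/(2^m-1)\le2t/2^m$. This proves the first claim. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** By (IW), choose $\Omega$ computable in polynomial time. Then $L$ is semantic, and $L\in\mathsf P$ by Proposition 8.

(a) Take a pseudorandom family from Fact B. For some integer $d\ge1$ and all large $\ell$, its members have circuits of size $\sigma=\ell^d$. Suppose $L$ has a black-box algorithm with polynomial time bound $T$. Apply Proposition 10 with $s=\sigma^c$ and $t=T(s)$. Then $\mathcal A$ runs in time $\mathrm{poly}(\ell)$ and distinguishes the family from a random function with advantage at least $1/3-o(1)$. This is a contradiction.

(b) Take a subexponentially secure family with exponent $\gamma$ and circuits of size $\sigma=\ell^d$. Given large $s$, put $\ell=\lfloor s^{1/(cd)}\rfloor$. Suppose $T(s)\le2^{\ell^{\gamma/2}}$. Then Proposition 10 gives a distinguisher of size at most $2^{\ell^\gamma}$ with advantage at least $1/4$, which is impossible. Hence $T(s)>2^{\ell^{\gamma/2}}=2^{s^{\Omega(1)}}$ for all large $s$.

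(c) Suppose $T(s)\le s^a$ for an integer $a\ge1$ and all large $s$. Put

$$\varepsilon=\frac1{60ac},\qquad\sigma=\lfloor2^{\varepsilon\ell}\rfloor,\qquad s=\sigma^c,\qquad t=s^a.$$

For large $\ell$, we have $\sigma\ge\ell$ and $t\le2^{\ell/60}\le2^{m/4}$. Let $p(h)$ be the acceptance probability of $\mathcal A^h$. By Proposition 10, $p(h)\ge1/4$ whenever $h$ has a circuit of size at most $\sigma$, while $\mathbb E_h\,p(h)\le10\cdot2^{-m/2}$.

Given the truth table of $h$, Fact A lets us estimate $p(h)$ to within $1/20$ in deterministic time $2^{O(\ell)}$. Consider the set of $h$ whose estimate is less than $1/8$. It contains no function with a circuit of size at most $\sigma$. It contains every $h$ with $p(h)\le1/20$, and by Markov's inequality these make up a $1-o(1)$ fraction of all functions. It is the required natural property. ∎

**Proof of Theorem 2.** Take any sampling sequence. Then $L\in\mathsf{P/poly}$ by Proposition 8. Repeat the proof of Theorem 1(a), using the nonuniform versions of Fact B and Proposition 10. ∎

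**Proof of Corollary 3.** Let $\pi$ be exponentially hard. Define a language as follows. On an input of length $2r$ or $2r+1$, read the first $r$ bits as a string $y$ and the next $r$ bits as an integer $i$. Accept if $1\le i\le r$, the string $y$ has a preimage under $\pi$, and the $i$-th bit of its least preimage is $1$.

This language is in $\mathsf E$, by exhaustive search. Given a circuit for it at either length, $r$ copies of that circuit invert $\pi$ on all $r$-bit images. So the language requires circuits of size $2^{\Omega(r)}$ at all large lengths, and (IW) holds. Since $\pi$ is one-way, Theorem 1(a) refutes BBH.

Finally, $\pi$ can be inverted bit by bit using $r$ satisfiability queries about circuits with $r$ inputs and size $\mathrm{poly}(r)$. That satisfiability problem therefore also requires circuits of size $2^{\Omega(r)}$. ∎

## 8. What remains open

The refutations are conditional, as is the refutation of the promise version in [1]. Propositions 8 and 10 themselves use no unproved assumption. In Theorem 1(a), (IW) serves only to make the sampling sequence computable in polynomial time. I do not know whether one-way functions alone refute the uniform hypothesis, or whether it can be refuted unconditionally.
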